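\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\title[Random attractors with multiplicative white noise]
{Random attractors for reaction-diffusion systems with multiplicative space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

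\begin{document}

\begin{abstract}
We prove that dissipative reaction-diffusion systems on the circle, driven by nonlinear multiplicative space-time white noise, have a compact random attractor. The noise coefficient is only locally Lipschitz, and it may be unbounded and degenerate. No stochastic flow is constructed or assumed. The solutions are embedded in a set-valued process, the attractor is obtained as a minimal attracting set, and its invariance follows from a closed graph property. Compactness comes from an inequality of Sudakov--Fernique type, which bounds the stochastic integrals of all solutions at once by the solution of a single dual equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent Reaction and diffusion in a one-dimensional medium, with fluctuations whose strength depends on the local state, are commonly modeled by It\^o systems
\begin{equation}\label{eq:main}
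\begin{cases}
\partial_tu=Au+f(u)+\sigma(u)\dot W, \quad t>s,\ x\in\T=\R/\mathbb Z,\\
u(s)=\xi\in X=C(\T;\R^m).
\end{cases}
\end{equation}
Here $A={\rm diag}(d_1,\dots,d_m)\partial_x^2$ with $d_k>0$, and $\dot W$ is a space-time white noise. If $\sigma=0$ and $f$ is dissipative, one compact set attracts all solutions, uniformly in the initial data. The stochastic counterpart of this set is the random attractor of H. Crauel and F. Flandoli \cite{CF}, which plays the same role, in the pullback sense, for almost every realization of the noise.

Random attractors are well understood for additive noise and for special linear multiplicative noises, which can be removed by a change of variables \cite{CF,GLS}. For a nonlinear $\sigma$, each solution is defined outside a null set that depends on $(s,\xi)$, and Kolmogorov's continuity theorem does not apply to the infinite-dimensional parameter $\xi$. The usual theory starts from a continuous stochastic flow, so this is a long-standing obstacle to the construction of attractors. We refer to \cite[Section 9.1.2]{DZ}, \cite{MZZ} and the introduction of \cite{HN}.

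Two kinds of results are available. The first concerns averages over the noise. It includes invariant measures for \eqref{eq:main} \cite{Cer}, moment bounds independent of the datum \cite{Cer,MW}, non-explosion for superlinear $\sigma$ \cite{Sal} and, for Hilbert--Schmidt noise, weak attractors in spaces of random variables \cite{Wang}. These results control $\sup_\xi\E\|u\|^p$, whereas a pathwise attractor requires the supremum to be taken inside the expectation. The second kind rests on pathwise solution theories. Rough paths give random dynamical systems and attractors when the noise is regular in space \cite{HN,YLZ}. Regularity structures give local pathwise solutions of the scalar equation \eqref{eq:main} \cite{HP}, and they have recently produced attractors for singular equations of parabolic Anderson and sine-Gordon type with bounded coefficients \cite{BN}. All these theories require several derivatives of $\sigma$. As far as we know, the existence of a random attractor for \eqref{eq:main} has remained open under the Lipschitz hypothesis of It\^o's theory, even for bounded $\sigma$.

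In this article we solve this problem for superlinearly dissipative $f$. We construct a set-valued process $U_\omega$ which, for each $(s,\xi)$, almost surely consists of the It\^o solution alone. We then find a compact random set $\cA$ such that
$$
\lim_{s\to-\infty}\dist\big(U_\omega(0,s;X),\cA(\omega)\big)=0,
\qquad
U_\omega(t,0;\cA(\omega))=\cA(\theta_t\omega),
$$
where $\theta$ is the shift of the noise (Theorems \ref{thm:process}, \ref{thm:attractor} and \ref{thm:invariance}). Every Lipschitz $\sigma$ is allowed, and so is superlinear growth in the range of exponents of \cite{Sal}. There is no smallness or nondegeneracy assumption, and no order structure is used.

The strategy is taken from M. Coti Zelati and P. Kalita \cite{CK}, who build on \cite{CCP}. They show that the attractor of a set-valued process, if defined by minimality, needs compactness but no continuity, and that a closed graph and strictness then yield invariance. This lets us bypass the construction of a flow: we make no claim that $U_\omega$ is single-valued at all data simultaneously. Set-valued random dynamical systems were introduced in \cite{CLV}, and minimal random attractors are studied in \cite{CS}.

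What has to be proved is that all solutions lie in one random compact set. Our main new tool, Lemma \ref{lem:comparison}, compares the supremum of their stochastic integrals with the $L^1$ norm of the solution of a single equation of parabolic Anderson type. Its proof combines Chatterjee's proof of the Sudakov--Fernique inequality \cite{Cha} with the time interpolation used in the duality theory of Markov processes \cite[Section 4.4]{EK}. Related comparison theorems, for one solution at a time, appear in \cite{CFG,JKM}.

\subsection{Plan of the article}
Section \ref{sec:setting} contains the assumptions and the abstract notions we need. In Section \ref{sec:conv} we prove the comparison inequality and deduce a H\"older bound for all stochastic convolutions at once. Section \ref{sec:diss} turns this bound into dissipativity and compactness. The processes and their attractors are constructed in Section \ref{sec:attr}. Section \ref{sec:ex} gives examples and shows that the attractor approaches the deterministic one as the noise vanishes.

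\section{The equation and its chains of solutions}\label{sec:setting}

\noindent Let $S(t)=e^{tA}$. We fix a norm $|\cdot|$ on $\R^m$ such that $S(t)$ is a contraction of $X$ for $\|\xi\|=\max_x|\xi(x)|$. The maximum norm always has this property, and every norm has it when the $d_k$ are equal. We write
$$
\partial(v;w)=\lim_{h\downarrow0}\frac{|v+hw|-|v|}{h},
\qquad
\dist(B,B')=\sup_{\xi\in B}\inf_{\xi'\in B'}\|\xi-\xi'\|.
$$
Matrices carry the operator norm. For a function $Z$ on $I\times\T$ we set
$$
[Z]_{\kappa,I}=\sup_{(t,x)\neq(t',x')}\frac{|Z(t,x)-Z(t',x')|}{(|t-t'|+|x-x'|^2)^\kappa}.
$$

\subsection{Assumptions}
Throughout, $f:\R^m\to\R^m$ and $\sigma:\R^m\to\R^{m\times\ell}$ satisfy the following conditions, with constants $C_0\geq1$, $c_0>0$, $\eta>0$ and $0\leq\nu<\eta/4$.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $f$ is locally Lipschitz and $|f(v)|\leq C_0(1+|v|)^{1+\eta}$.
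\item\label{H2} $\partial(v;f(v+w))\leq-c_0|v|^{1+\eta}$ whenever $|v|\geq C_0(1+|w|)$.
\item\label{H3} $|\sigma(0)|\leq C_0$ and $|\sigma(v)-\sigma(w)|\leq C_0(1+|v|+|w|)^\nu|v-w|$.
\end{enumerate}

Let $(\Omega,\PP)$ be the canonical space of a sequence $(\omega_k)$ of independent two-sided Brownian motions, with the shift $\theta_r\omega=\omega(r+\cdot)-\omega(r)$. Put $W=\sum_k\omega_ke_k$, where $(e_k)$ is an orthonormal basis of $L^2(\T;\R^\ell)$. The filtration $(\cF_t)$ is the usual augmentation of the one generated by the increments before time $t$.

Solutions are understood in the mild sense. We use the following standard facts \cite{Wal,DZ}. An equation with bounded data and predictable coefficients, uniformly Lipschitz in the unknown and bounded at zero, has a unique continuous solution. Its supremum over a bounded time interval has all moments. Uniqueness also holds up to a stopping time. By truncation, \eqref{eq:main} has a unique maximal solution $u^{s,\xi}$, and Lemma \ref{lem:shell} will show that it is global. For fixed $r,s,\xi$, almost surely,
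\begin{equation}\label{eq:shift}
u^{s,\xi}(t,\theta_r\omega)=u^{s+r,\xi}(t+r,\omega),\qquad\forall t\geq s.
\end{equation}
We denote by $\sigma_R$ the composition of $\sigma$ with the radial retraction onto the ball of radius $R$.

\subsection{Chains}
Fix a countable dense set $D\subset X$. To obtain a process that is stable under concatenation, we allow solutions to make jumps of small total size, as in Easton's strong chains \cite{Eas}.

\begin{definition}
Choose rationals $s_0<\dots<s_k$ and pairs $(a_l,\xi_l)\in\Q\times D$ with $a_l\leq s_l$, and put $s_{k+1}=\infty$. The associated \emph{chain} is the process $u$ equal to $u^{a_l,\xi_l}$ on $[s_l,s_{l+1})$, extended by $u(t)=u(s_0)$ for $t<s_0$. Its \emph{starting time} and its \emph{cost} are
$$
s(u)=s_0,\qquad J(u)=\sum_{l=1}^k\|u(s_l)-u(s_l-)\|.
$$
The chain is \emph{simple} if $k=0$.
\end{definition}

There are countably many chains. The restriction of a chain to a later rational starting time is a chain whose cost is no larger.

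\subsection{Set-valued processes}
We follow the terminology of \cite{CK}. An \emph{m-process} is a family of nonempty sets $U(t,s;\xi)\subset X$, for $t\geq s$ and $\xi\in X$, with $U(s,s;\xi)=\{\xi\}$ and
$$
U(t,s;\xi)\subset U(t,r;U(r,s;\xi)),\qquad s\leq r\leq t.
$$
It is \emph{strict} if these inclusions are equalities, and \emph{closed} if each $U(t,s;\cdot)$ has closed graph. A family $\{K(t)\}$ is \emph{pullback attracting} if $\dist(U(t,s;B),K(t))\to0$ as $s\to-\infty$, for all $t$ and all bounded $B$. The \emph{pullback attractor} is a pullback attracting family of compact sets that is minimal among such families of closed sets.

\begin{theorem}[{\cite[Theorem 2.14]{CK}}]\label{thm:CK}
Let $U$ be an m-process. Suppose that for every $t$, every bounded $B$ and every $s_n\to-\infty$, each sequence $\xi_n\in U(t,s_n;B)$ has a convergent subsequence. Then there is a smallest pullback attracting family of closed sets.
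\end{theorem}

\section{Uniform bounds for stochastic convolutions}\label{sec:conv}

\noindent It is convenient to collect the initial datum, the jumps and the drift of a chain in one object. A \emph{forcing} is an $X$-valued random measure
$$
V({\rm d}t)=\sum_l\zeta_l\,\delta_{t_l}({\rm d}t)+b(t)\dd t.
$$
Here the times $t_l$ are deterministic and finite in number, $\zeta_l$ is $\cF_{t_l}$-measurable, and $b$ is progressively measurable. The \emph{mass} of $V$ up to time $t$ is
$$
|V|(t)=\sum_{t_l\leq t}\|\zeta_l\|+\int_{r\leq t}\|b(r)\|\dd r.
$$
Let $g(t,x,\omega,z)\in\R^{m\times\ell}$ be predictable and $L$-Lipschitz in $z\in\R^m$; we abbreviate it to $g(z)$. We study families of solutions of
\begin{equation}\label{eq:z}
z_i(t)=\int_{[s_i,t]}S(t-r)V_i({\rm d}r)+Z_i(t),\qquad
Z_i(t)=\int_{s_i}^tS(t-r)g(z_i(r))\dd W(r),
\end{equation}
which share the same $g$ and $W$.

Up to the statement of Proposition \ref{prop:holder}, the norm on $\R^m$ is the Euclidean one, and $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2$. We put $\|\gamma\|_1=\sum_k\int_\T|\gamma^k|$, so that
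\begin{equation}\label{eq:pairing}
|\langle S(h)\zeta,\gamma\rangle|\leq\|\zeta\|\,\|\gamma\|_1,\qquad h\geq0.
\end{equation}

\subsection{A comparison inequality}
Let $\phi\in C([0,T]\times\T;\R^m)$, and let $\dot B$ be an $\R^m$-valued space-time white noise on a second probability space, independent of the first. The \emph{dual equation} is
\begin{equation}\label{eq:dual}
\partial_r\gamma=A\gamma+L|\phi+\gamma|\dot B,\qquad\gamma(0)=0.
\end{equation}
We set $\gamma^*(r)=\sup_{r'\leq r}\|\gamma(r')\|_1$.

\begin{lemma}\label{lem:comparison}
Assume $g(0)=0$. Let $z_1,\dots,z_N$ solve \eqref{eq:z} on $[0,T]$ with $s_i=0$ and $|V_i|(T)\leq1$, and let
$$
M_i(t)=\int_0^t\big\langle\phi(T-r),g(z_i(r))\dd W(r)\big\rangle.
$$
Then, for every $p\geq2$,
$$
\E\max_{i\leq N}\big(M_i(T)\big)_+^p\leq\E\,\gamma^*(T)^p.
$$
\end{lemma}

\begin{proof}
We proceed in three steps.

\medskip
\noindent\emph{Step 1. A smooth maximum.} For $\beta>0$ and $y\in\R^N$ let
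$$
\Lambda(y)=\frac1\beta\log\Big(e^p+\sum_ie^{\beta y_i}\Big),\qquad\Theta=\Lambda^p.
$$
Then $\Theta$ is increasing in each variable, its first two derivatives grow polynomially, and
\begin{equation}\label{eq:softmax}
0\leq\Lambda(y)-\max_i(y_i)_+\leq\beta^{-1}\big(p+\log(N+1)\big).
\end{equation}
The numbers $\pi_i=\partial_i\Lambda$ are positive, their sum $\pi$ is less than one, and
$$
\partial_{ij}\Theta=p\Lambda^{p-2}\big[(p-1-\beta\Lambda)\pi_i\pi_j+\beta\Lambda\pi_i\delta_{ij}\big].
$$
Since $\beta\Lambda\geq p$, we have $\partial_{ij}\Theta\leq0$ for $i\neq j$. Moreover,
$$
\sum_j\partial_{ij}\Theta=p\Lambda^{p-2}\pi_i\big[(p-1)\pi+\beta\Lambda(1-\pi)\big]\geq0.
$$
For vector-valued functions $a_1,\dots,a_N$ in $L^2$, define
$$
Q(y;a)=\sum_{i,j}\partial_{ij}\Theta(y)\langle a_i,a_j\rangle
=\sum_i\Big(\sum_j\partial_{ij}\Theta\Big)\|a_i\|_{L^2}^2-\sum_{i<j}\partial_{ij}\Theta\,\|a_i-a_j\|_{L^2}^2.
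$$
By the signs just found, $Q(y;a)\leq Q(y;a')$ whenever
\begin{equation}\label{eq:dominate}
\|a_i\|_{L^2}\leq\|a_i'\|_{L^2},\qquad\|a_i-a_j\|_{L^2}\leq\|a_i'-a_j'\|_{L^2},\qquad\forall i,j.
\end{equation}

\medskip
\noindent\emph{Step 2. Interpolation.} Fix $h>0$. For $t,r\in[0,T]$ let
$$
y_i(t,r)=M_i(t)+\langle S(h)z_i(t),\gamma(r)\rangle+\big(1-|V_i|(t)\big)\gamma^*(r)
$$
and $H(t,r)=\E\,\Theta(y(t,r))$. Define also
\begin{align*}
a_i(t,r)&=g(z_i(t))^\top\big(\phi(T-t)+S(h)\gamma(r)\big),\\
a_i'(t,r)&=L|\phi(r)+\gamma(r)|\,S(h)z_i(t),\\
P(t,r)&=\sum_i\partial_i\Theta(y(t,r))\,\langle AS(h)z_i(t),\gamma(r)\rangle.
\end{align*}

First freeze $r$ and $B$. Testing \eqref{eq:z} with the smooth function $S(h)\gamma(r)$ gives
$$
{\rm d}_ty_i=\langle AS(h)z_i,\gamma\rangle\dd t+\langle a_i,{\rm d}W\rangle+\big[\langle S(h)V_i({\rm d}t),\gamma\rangle-\gamma^*\dd|V_i|\big].
$$
By \eqref{eq:pairing}, the last bracket is a nonpositive measure, atoms included. Since $\Theta$ is increasing, It\^o's formula yields, for $t<t'$,
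\begin{equation}\label{eq:forward}
H(t',r)-H(t,r)\leq\int_t^{t'}\E\big[P+\tfrac12Q(y;a)\big](\vartheta,r)\dd\vartheta.
\end{equation}
Next freeze $t$ and $W$. By \eqref{eq:dual},
$$
{\rm d}_ry_i=\langle AS(h)z_i,\gamma\rangle\dd r+\langle a_i',{\rm d}B\rangle+(1-|V_i|)\dd\gamma^*.
$$
The last term is nonnegative, so for $r<r'$,
\begin{equation}\label{eq:backward}
H(t,r')-H(t,r)\geq\int_r^{r'}\E\big[P+\tfrac12Q(y;a')\big](t,\vartheta)\dd\vartheta.
\end{equation}
In both cases the stochastic integrals have mean zero, because the suprema of $|M_i|$, $\|z_i\|$ and $\|\gamma\|$ have all moments. The same fact justifies the uses of dominated convergence below.

Take a partition $0=t_0<\dots<t_n=T$. Apply \eqref{eq:forward} on $[t_k,t_{k+1}]$ with $r=T-t_{k+1}$, subtract \eqref{eq:backward} on $[T-t_{k+1},T-t_k]$ with $t=t_k$, and sum over $k$. The left-hand sides add up to $H(T,0)-H(0,T)$. The integrand of \eqref{eq:forward} is continuous in $r$, and that of \eqref{eq:backward} is continuous in $t$ outside a finite set. As the mesh tends to zero, the terms containing $P$ therefore cancel, and
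\begin{equation}\label{eq:interp}
H(T,0)-H(0,T)\leq\frac12\int_0^T\E\big[Q(y;a)-Q(y;a')\big](t,T-t)\dd t.
\end{equation}

\medskip
\noindent\emph{Step 3. Conclusion.} The operator $A$ no longer appears in \eqref{eq:interp}, so we may let $h\to0$. For $h=0$ and $r=T-t$ we have
$$
a_i=g(z_i(t))^\top(\phi+\gamma)(r),\qquad a_i'=L|(\phi+\gamma)(r)|\,z_i(t).
$$
Since $g$ is $L$-Lipschitz and vanishes at zero, \eqref{eq:dominate} holds. Hence $H(T,0)\leq H(0,T)$. Now $y_i(T,0)=M_i(T)$, while $y_i(0,T)\leq\gamma^*(T)$ because $\|z_i(0)\|\leq|V_i|(0)$. We conclude by letting $\beta\to\infty$ in \eqref{eq:softmax}.
\end{proof}

\subsection{The dual equation}
Let $G^k_r$ and $q_r$ be the heat kernels on $\T$ with diffusivities $d_k$ and $2\max_kd_k$, respectively. Terms containing a kernel at a nonpositive time are understood to vanish. For $0<r\leq1$, $h\geq0$ and $0<\kappa<1/4$, the Gaussian formula gives
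\begin{gather}
G^k_r\leq Cq_r,\qquad q_r\leq Cr^{-1/2},\qquad\int_\T q_r^{1/2}\leq Cr^{1/4},\label{eq:ker1}\\
|G^k_r(x)-G^k_r(x')|\leq C|x-x'|^{2\kappa}r^{-\kappa}\big(q_r(x)+q_r(x')\big),\label{eq:ker2}\\
|G^k_r-G^k_{r-h}|\leq Ch^\kappa\big(r^{-\kappa}q_r+(r-h)^{-\kappa}q_{r-h}\big).\label{eq:ker3}
\end{gather}
The last two bounds follow from the first if $|x-x'|^2\geq r$, respectively $2h\geq r$, and from the mean value theorem otherwise.

\begin{lemma}\label{lem:dual}
Let $T\leq1$ and $0<\kappa<1/4$. Suppose that, for some $r_l\geq0$ and $x_l\in\T$,
$$
|\phi(r,x)|\leq\sum_{l=1}^3(r-r_l)^{-\kappa}q_{r-r_l}(x-x_l).
$$
Then $\|\gamma^*(T)\|_{L^p}\leq CL$ for every $p\geq2$. The constant depends only on $\kappa$, $p$, $A$ and an upper bound for $L^4T$.
\end{lemma}

\begin{proof}
For $\alpha>0$ let
$$
k_\alpha(r,x)=\frac{r^{\alpha-1}}{\Gamma(\alpha)}q_r(x),\qquad K_\alpha(r,x)=\sum_{l=1}^3k_\alpha(r-r_l,x-x_l).
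$$
For convolution in space and time, $k_\alpha*k_{\alpha'}=k_{\alpha+\alpha'}$. Put $\alpha=1/2-2\kappa$. By \eqref{eq:ker1}, $|\phi|^2\leq CK_\alpha$ and $(G^k)^2\leq Ck_{1/2}$.

The function $\mu(r,x)=\|\gamma(r,x)\|_{L^p}^2$ is bounded. The Burkholder--Davis--Gundy and Minkowski inequalities give $\mu\leq CL^2k_{1/2}*(|\phi|^2+\mu)$. By iteration,
$$
|\phi|^2+\mu\leq C\sum_{j\geq0}(CL^2)^jK_{\alpha+j/2}
\leq CK_\alpha\sum_{j\geq0}\frac{(CL^2\sqrt T)^j}{\Gamma(\alpha+j/2)}\leq CK_\alpha.
$$
We now use the factorization formula \cite[Section 5.3]{DZ} with exponent $a=1/4-\kappa$:
\begin{align*}
\gamma(r)&=\frac{\sin\pi a}{\pi}\int_0^r(r-r')^{a-1}S(r-r')Y(r')\dd r',\\
Y(r)&=L\int_0^r(r-r')^{-a}S(r-r')|\phi+\gamma|(r')\dd B(r').
\end{align*}
The same two inequalities yield
$$
\|Y(r,x)\|_{L^p}^2\leq CL^2(k_{2\kappa}*K_\alpha)(r,x)=CL^2K_{1/2}(r,x).
$$
By \eqref{eq:ker1}, $\int_\T K_{1/2}(r,x)^{1/2}\dd x\leq C$. Hence $\E\|Y(r)\|_1^p\leq CL^p$ for all $r\leq T$. We may assume $p>1/a$. Since $S$ contracts $\|\cdot\|_1$, H\"older's inequality gives $\gamma^*(T)^p\leq C\int_0^T\|Y(r)\|_1^p\dd r$, and the claim follows.
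\end{proof}

\subsection{A H\"older bound for all solutions}
We return to the norm on $\R^m$ fixed in Section \ref{sec:setting}.

\begin{proposition}\label{prop:holder}
Let $I$ be a compact interval of length $\tau\leq\min\{1,L^{-4}\}$. Let $\delta>0$ and assume $|g(0)|\leq L\delta$. For $i$ in a countable set, let $s_i\in I$ be deterministic and let $T_i\geq s_i$ be a stopping time. Suppose that \eqref{eq:z} and $|V_i|\leq\delta$ hold on $I_i=I\cap[s_i,T_i)$. Then, for $0<\kappa<1/4$ and $p\geq2$,
$$
\Big\|\sup_i\,[Z_i]_{\kappa,I_i}\Big\|_{L^p}\leq CL\delta,
$$
where $C$ depends only on $\kappa$, $p$, $A$ and the norm of $\R^m$.
\end{proposition}

\begin{proof}
We may take $I=[0,\tau]$ and, by monotone convergence, a finite family. Replace $V_i$ by its restriction to $I_i$ and solve \eqref{eq:z} on $[s_i,\tau]$. By uniqueness, this does not change $z_i$ on $I_i$. Set $z_i=Z_i=0$ before $s_i$.

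Next add a scalar component $z_i^0=\delta\mathbf 1_{\{t\geq s_i\}}$, which is forced by an atom at $s_i$ and carries no noise. Replace $g(z)$ by
$$
g(z)-g(0)+\delta^{-1}z^0g(0).
$$
This coefficient vanishes at the origin and is $CL$-Lipschitz. The enlarged processes solve \eqref{eq:z} from time $0$, with the same $Z_i$. After passing to the Euclidean norm and dividing by $C\delta$, we are in the situation of Lemma \ref{lem:comparison}, with $CL$ in place of $L$.

Fix a component $k$ and points $(t,x)$, $(t',x')$ with $h=t-t'\geq0$. Put $\varrho=h+|x-x'|^2$. Then $Z_i^k(t,x)-Z_i^k(t',x')$ is the variable $M_i(T)$ for $T=t$ and for the function $\phi$ whose only nonzero component is
$$
\phi^k(r,\cdot)=G^k_r(\cdot-x)-G^k_{r-h}(\cdot-x').
$$
By \eqref{eq:ker2}--\eqref{eq:ker3}, $\phi/(C\varrho^\kappa)$ satisfies the bound of Lemma \ref{lem:dual}. It becomes continuous after multiplication by a cut-off in $r$, with values in $[0,1]$, that vanishes near $0$ and $h$. Apply Lemmata \ref{lem:comparison} and \ref{lem:dual} to the resulting function and to its negative. Since $\phi$ is square integrable, the stochastic integrals converge in probability when the cut-off is removed. Fatou's lemma gives
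$$
\Big\|\max_i|Z_i(t,x)-Z_i(t',x')|\Big\|_{L^p}\leq CL\varrho^\kappa
$$
for all $\kappa<1/4$ and $p\geq2$. Finally, apply Kolmogorov's continuity theorem to the field $(Z_i(t,x))_i$, with the maximum norm over $i$. The parameter $(t,x)$ is two-dimensional, and the constants in that theorem do not depend on the target normed space. This proves the claim.
\end{proof}

\section{Dissipativity and compactness}\label{sec:diss}

\noindent A chain $u$ with starting time $s$ solves \eqref{eq:z} with $g=\sigma$. Its forcing consists of $u(s)$, the jumps, and $f(u)\dd t$. We denote its stochastic convolution by $Z^u$. Proposition \ref{prop:holder} controls all the $Z^u$ on a single event, on which we can argue pathwise.

\subsection{Dissipative a priori estimates}
Fix any $\kappa\in(\nu/\eta,1/4)$, and choose rationals $\tau_j$ with
$$
4^{1+\eta}\leq c_0\,2^{j\eta}\tau_j\leq2\cdot4^{1+\eta}.
$$
We work on a geometric sequence of amplitudes, as is done in \cite{Sal} for a single solution.

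\begin{lemma}\label{lem:shell}
The solutions of \eqref{eq:main} are global. For each integer $T\geq1$ there is a random integer $j_T$, with $\E\,2^{pj_T}<\infty$ for all $p$, such that the following holds almost surely. Let $j\geq j_T$, and let $u$ be a chain with $J(u)\leq1$, $s=s(u)\in[-T,T]$ and $\|u(s)\|\leq2^j$. Then, with $I=[s,s+\tau_j]$,
\begin{equation}\label{eq:shell}
\sup_{t\in I}\|u(t)\|\leq2^{j+1},\qquad\|u(s+\tau_j)\|\leq2^{j-1}.
\end{equation}
Moreover, there is a function $\psi$ with $\psi(s)=0$ such that
\begin{equation}\label{eq:split}
\sup_{t\in I}\|u(t)-S(t-s)u(s)-\psi(t)\|\leq J(u),\qquad[\psi]_{\kappa,I}\leq C2^{j(1+\eta)}.
\end{equation}
All bounds depend on $\sigma$ only through the constants in \ref{H3}.
\end{lemma}

\begin{proof}
The argument only involves processes stopped before explosion, and we use it twice. Applied first to the restrictions of one solution $u^{s,\xi}$ to starting times in $s+\Q$, it gives \eqref{eq:shell}, and hence global existence by iteration. All chains are then defined for all times, and we apply it to them.

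Let $\rho=2^j$ be large. Stop a chain when $\|u\|\geq3\rho$ or when the total size of its jumps exceeds one, and stop it at once if $\|u(s)\|>\rho$. Until then it solves \eqref{eq:z} with $g=\sigma_{3\rho}$, for which we can take $L=C\rho^\nu$. By \ref{H1}, the mass of its forcing during a time $2\tau_j$ is at most $\delta=C\rho$. Also $L^4\tau_j\to0$, since $4\nu<\eta$.

Let $\eps=1/(8C_0)$. On each interval $[l\tau_j,(l+2)\tau_j]$, $l\in\mathbb Z$, that meets $[-T,T]$, apply Proposition \ref{prop:holder} to all chains starting in that interval. There are at most $CT\rho^\eta$ such intervals. By Markov's inequality,
\begin{equation}\label{eq:good}
[Z^u]_\kappa\leq\eps\rho\,\tau_j^{-\kappa}
\end{equation}
holds on all of them, for all these stopped chains, outside an event of probability at most
$$
CT\rho^\eta\big(L\delta\tau_j^\kappa/\rho\big)^p\leq CT\rho^{\eta-p(\kappa\eta-\nu)}.
$$
Here $p$ is arbitrary and $\kappa\eta>\nu$. Let $j_T$ be the first index, beyond a large deterministic one, from which on none of these events occurs. Then $2^{j_T}$ has all moments.

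Let $j$ and $u$ be as in the statement; we may assume $\rho\geq16C_0$. Write $u=v+w$, where
$$
v(t)=S(t-s)u(s)+\int_s^tS(t-r)f(u(r))\dd r.
$$
The function $w$ is the sum of $Z^u$ and the contributions of the jumps. On $I$, before the stopping time, \eqref{eq:good} gives $\|w\|\leq\eps\rho+1$. In particular $C_0(1+\|w\|)\leq\rho/4$.

As $h\downarrow0$ we have $v(t+h)=S(h)[v(t)+hf(u(t))]+o(h)$. Since $S(h)$ is a contraction, the upper right Dini derivative of $\|v\|$ satisfies
$$
D^+\|v(t)\|\leq\max\big\{\partial\big(v(t,x);f(u(t,x))\big):|v(t,x)|=\|v(t)\|\big\}.
$$
By \ref{H2}, this is at most $-c_0(\rho/4)^{1+\eta}\leq-\rho/\tau_j$ whenever $\|v(t)\|\geq\rho/4$. Thus $\|v\|\leq\rho$ and $\|u\|\leq5\rho/4$. The jumps have total size at most one, so the chain is not stopped in $I$. We also get $\|v(s+\tau_j)\|\leq\rho/4$, and \eqref{eq:shell} follows.

For \eqref{eq:split}, take $\psi(t)=Z^u(t)+\int_s^tS(t-r)f(u(r))\dd r$. The first term is bounded by \eqref{eq:good}, and the second by \ref{H1} and \eqref{eq:ker2}--\eqref{eq:ker3}.
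\end{proof}

We can iterate \eqref{eq:shell} along the restrictions of a chain. If $j\geq j_T$, $J(u)\leq1$ and $-T\leq s(u)\leq t\leq T$, we obtain
\begin{equation}\label{eq:down}
\|u(t)\|\leq2^{j+1}\qquad\text{if}\quad\|u(s(u))\|\leq2^j\quad\text{or}\quad t\geq s(u)+\sum_{i>j}\tau_i.
\end{equation}
The last sum tends to zero as $j\to\infty$.

\subsection{Compactness}
In the next two lemmata the exceptional null set does not depend on the sequence of chains, which may therefore be chosen depending on $\omega$.

\begin{lemma}\label{lem:compact}
Almost surely, every sequence of chains with $J(u_n)\to0$ and starting times $s_n$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $\limsup s_n<t$, then $\{u_n(t)\}$ is relatively compact in $X$.
\item If $s_n$ and $u_n(s_n)$ converge, then a subsequence of $u_n$ converges locally uniformly on $\R$ to a continuous path.
\end{enumerate}
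\end{lemma}

\begin{proof}
(i) By \eqref{eq:down}, applied to restrictions if necessary, there are $h>0$ and a large $j$ such that $\|u_n\|\leq2^j$ on $[t-h,t]$ for large $n$. Restrict the chains to a rational starting time $s<t$ so close to $t$ that $s>\limsup s_n$ and $t-s<\min\{h,\tau_j\}$. The claim follows from \eqref{eq:split}, because $S(t-s)$ is a compact operator and bounded sets of $C^{2\kappa}$ are relatively compact in $X$.

(ii) Fix a large $T$. By \eqref{eq:down}, the chains are bounded by some $2^j$, $j\geq j_T$, up to time $T$. By \eqref{eq:split} and the Arzel\`a--Ascoli theorem, a subsequence of $u_n(s_n+\cdot)$ converges uniformly on $[0,\tau_j]$ to a continuous path. In particular $u_n(s_n+\tau_j)$ converges along it, and we can repeat the argument until time $T$ is reached. A diagonal argument in $T$ finishes the proof.
\end{proof}

\subsection{Stability of a fixed solution}
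We extend $u^{s,\xi}$ by the value $\xi$ before time $s$.

\begin{lemma}\label{lem:stable}
Fix $(s,\xi)\in\R\times X$. Almost surely, every sequence of chains with $J(u_n)\to0$, $s(u_n)\to s$ and $u_n(s(u_n))\to\xi$ converges to $u^{s,\xi}$ locally uniformly on $\R$.
\end{lemma}

\begin{proof}
Put $v=u^{s,\xi}$. By Lemma \ref{lem:compact}(ii), we may restrict the chains to slightly later starting times, and so assume $s(u_n)>s$. By \eqref{eq:down}, they are uniformly bounded on bounded time intervals. It is thus enough to fix integers $R,T$ and to prove convergence on $[s,s+T]$ for sequences such that $\|u_n\|<R$ and $\|v\|<R$ there.

While both norms are less than $R$, the difference $z=u-v$ of a chain and $v$ solves \eqref{eq:z} with
$$
g(t,x,z)=\sigma_R(v(t,x)+z)-\sigma_R(v(t,x)).
$$
Its forcing consists of its initial value, the jumps of $u$, and a drift of norm at most $C_R\|z\|$.

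Split $[s,s+T]$ into closed intervals $I^0,\dots,I^{k-1}$ of length $\tau=T/k$, and put $\delta_l=4^{l-2k}$. On $I^l$, start each difference at the later of $s(u)$ and $\min I^l$. Stop it when the mass of its forcing reaches $2\delta_l$, or when $\|u\|$ or $\|v\|$ reaches $R$. By Proposition \ref{prop:holder}, for large $k$, the stochastic convolutions of all these differences are bounded by $\delta_l$, for every $l$, outside an event of probability at most $Ck^{1-p\kappa}$. For large $p$ this is summable in $k$. Almost surely, then, the bounds hold for all large $k$.

Take such a $k$ with $3C_R\tau<1$. Suppose that $\|z\|+J(u)\leq\delta_l$ at the time when $z$ is started in $I^l$. Before the stopping time we have $\|z\|\leq3\delta_l$. Up to and including that time, the mass is therefore at most $\delta_l+3C_R\tau\delta_l<2\delta_l$. Hence $z$ is not stopped in $I^l$, and $\|z\|+J(u)\leq\delta_{l+1}$ throughout $I^l$.

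By induction, if $\|z(s(u))\|+J(u)\leq4^{-2k}$, then $\|z\|\leq4^{-k}$ on $[s(u),s+T]$. For each $k$, this applies to $u_n$ when $n$ is large.
\end{proof}

\section{The set-valued processes and their attractors}\label{sec:attr}

\noindent We now pass from chains to processes. Two closures are natural. Simple chains give a closed process, and arbitrary chains give a possibly larger one which is also strict.

\subsection{Construction of the processes}
Let $\mathcal Y=\R\times C(\R;X)$, with locally uniform convergence in the second factor. This is a Polish space. Let $\cS(\omega)$ be the set of $(s,v)\in\mathcal Y$ for which there are chains with
$$
s(u_n)\to s,\qquad J(u_n)\to0,\qquad u_n\to v\ \text{ locally uniformly}.
$$
Define $\cS^0(\omega)\subset\cS(\omega)$ in the same way, using simple chains only.

\begin{theorem}\label{thm:process}
Assume \ref{H1}--\ref{H3}. For all $\omega$ in a $\theta$-invariant set $\Omega_0$ of full measure, there are closed m-processes $U^0_\omega\subset U_\omega$ with compact values, and $U_\omega$ is strict. Both have the following properties.
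\begin{enumerate}[label=(\roman*)]
\item $U_{\theta_r\omega}(t,s;\cdot)=U_\omega(t+r,s+r;\cdot)$ for all $\omega\in\Omega_0$, $r\in\R$ and $t\geq s$.
\item $U_\omega(t,s;X)$ is relatively compact for all $\omega\in\Omega_0$ and $t>s$.
\item For each $(s,\xi)$, almost surely, $U_\omega(t,s;\xi)=\{u^{s,\xi}(t,\omega)\}$ for all $t\geq s$.
\end{enumerate}
\end{theorem}

\begin{proof}
The sets $\cS$ and $\cS^0$ are closed. Almost surely, both satisfy (P1)--(P3) below, and $\cS$ also satisfies (P4).
\begin{enumerate}[label=(P\arabic*)]
\item The map $(s,v)\mapsto(s,v(s))$ from the set to $\R\times X$ is onto and proper.
\item For $s<t$, the values $v(t)$ of the elements $(s,v)$ form a relatively compact set.
\item If $(s,v)$ is an element and $r\geq s$, then so is $(r,v(\max\{\cdot,r\}))$.
\item If $(s,v)$ and $(r,v')$ are elements, $r>s$ and $v(r)=v'(r)$, then so is $(s,v'')$, where $v''$ equals $v$ before $r$ and $v'$ afterwards.
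\end{enumerate}
Indeed, surjectivity in (P1) follows from Lemma \ref{lem:compact}(ii) and the density of $\Q\times D$. Properness and (P2) follow from Lemma \ref{lem:compact} after approximating elements by chains. For (P3), restrict the approximating chains to rational times tending to $r$. For (P4), let $u_n\to v$ and $u_n'\to v'$, and switch from $u_n$ to $u_n'$ at time $s(u_n')$. The additional jump tends to zero.

\medskip
\noindent\emph{Stationarity.} Fix $r\in\R$, and define $\cS'$ like $\cS$, with $\Q+r$ in place of $\Q$. By Lemma \ref{lem:stable}, almost surely each $u^{a,\xi}$ with $(a,\xi)\in(\Q+r)\times D$ is a locally uniform limit of solutions $u^{a_n,\xi}$ with rational $a_n\uparrow a$.

Given a chain $u'$ based on $\Q+r$, move its starting and switching times slightly to the right, to rational times, and replace its pieces by such approximations. For any $\eps,T>0$, this produces a chain $u$ with the same number of pieces and
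$$
|s(u)-s(u')|\leq\eps,\qquad J(u)\leq J(u')+\eps,\qquad\sup_{t\leq T}\|u(t)-u'(t)\|\leq J(u')+\eps.
$$
Thus $\cS'\subset\cS$ almost surely, and by symmetry the two sets are equal. In view of \eqref{eq:shift}, for each $r$ we have almost surely
\begin{equation}\label{eq:equiv}
\cS(\theta_r\omega)=\{(s-r,v(\cdot+r)):(s,v)\in\cS(\omega)\}.
\end{equation}
The same holds for $\cS^0$.

\medskip
\noindent\emph{Removal of the null sets.} The graph of $\cS$ is measurable, since it is described by countably many conditions on chains. By the measurable projection theorem, $\cS$ agrees almost surely with a Borel map into the standard Borel space of closed subsets of $\mathcal Y$, endowed with the Effros structure. Time translation is a Borel action on that space.

We use \cite[Proposition B.5]{Zim}. It states that a Borel map between standard Borel $\R$-spaces which, for each $r$, is equivariant almost everywhere for an invariant measure on its domain, agrees almost everywhere with an exactly equivariant Borel map defined on an invariant set of full measure. Replace $\cS$ and $\cS^0$ by such versions. Properties (P1)--(P4) and the inclusion $\cS^0\subset\cS$ are preserved by translations. Hence they hold on an invariant set $\Omega_0$ of full measure, on which \eqref{eq:equiv} is valid for all $r$.

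\medskip
\noindent\emph{Conclusion.} Define
$$
U_\omega(t,s;\xi)=\{v(t):(s,v)\in\cS(\omega),\ v(s)=\xi\},
$$
and define $U^0_\omega$ likewise from $\cS^0$. By (P1), the values are nonempty and compact, and the graphs are closed. Property (P3) gives the inclusion required of an m-process, and (P4) gives strictness. Finally, (i) follows from \eqref{eq:equiv}, (ii) from (P2), and (iii) from Lemma \ref{lem:stable}.
\end{proof}

\subsection{Existence and minimality}
The attractor can now be obtained without any continuity of the solution maps.

\begin{theorem}\label{thm:attractor}
Assume \ref{H1}--\ref{H3}. For all $\omega$ in a $\theta$-invariant set of full measure, $U_\omega$ has a pullback attractor, of the form $\{\cA(\theta_t\omega):t\in\R\}$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $\dist(U_\omega(t,s;X),\cA(\theta_t\omega))\to0$ as $s\to-\infty$, for every $t$;
\item $\cA(\theta_t\omega)\subset U_\omega(t,s;\cA(\theta_s\omega))$ for all $t\geq s$;
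\item $\cA$ is an $\cF_0$-measurable compact random set, and
$$
\E\sup_{\xi\in\cA}\|\xi\|_{C^\alpha}^p<\infty,\qquad\forall\,0<\alpha<1/2,\ 1\leq p<\infty.
$$
\end{enumerate}
The same statements hold for $U^0_\omega$, with an attractor $\cA^0\subset\cA$.
\end{theorem}

\begin{proof}
We write $U=U_\omega$. For $U^0_\omega$ the proof is the same, with simple chains.

The sets $U(t,s;X)$ shrink as $s$ decreases, and they are relatively compact for $s<t$. Theorem \ref{thm:CK} therefore gives a smallest closed pullback attracting family $\{K_{\min}(t)\}$. The nonempty compact sets
$$
K(t)=\bigcap_{s<t}\overline{U(t,s;X)}
$$
attract all of $X$, so $K_{\min}(t)\subset K(t)$. In particular $K_{\min}(t)$ is compact, and $K_{\min}$ is the pullback attractor. Put $\cA(\omega)=K(0)$, so that $K(t)=\cA(\theta_t\omega)$ and (i) holds. We prove (ii) and (iii), and then show that $K=K_{\min}$.

For (ii) we argue as in \cite[Proposition 4.2]{CK}. A point $\xi\in K(t)$ is a limit of points $\xi_n\in U(t,-n;X)$. For large $n$, we have $\xi_n\in U(t,s;\zeta_n)$ with some $\zeta_n\in U(s,-n;X)$. A subsequence of $\zeta_n$ converges to a point $\zeta\in K(s)$. Since the graph is closed, $\xi\in U(t,s;\zeta)$.

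For (iii), let $B_n$ be the closure of the set of values $u(0)$ of chains with $s(u)\leq-n$ whose jumps up to time $0$ have total size at most $1/n$. Later jumps can be omitted without changing $u(0)$. Each $B_n$ is an $\cF_0$-measurable random closed set, and almost surely it contains $K(0)$. By Lemma \ref{lem:compact}, any sequence $\xi_n\in B_n$ has a convergent subsequence, whose limit lies in $U(0,-k;X)$ for every $k$. Hence
\begin{equation}\label{eq:Bn}
\dist(B_n,\cA)\to0\qquad\text{almost surely}.
\end{equation}
It follows that $\dist(\{\xi\},\cA)=\lim_n\dist(\{\xi\},B_n)$ is $\cF_0$-measurable for every $\xi$.

Choose a deterministic $j_*$ with $\sum_{i>j_*}\tau_i\leq1/2$. Let $j=\max\{j_1,j_*\}$, where $j_1$ is the index of Lemma \ref{lem:shell} for $T=1$. By \eqref{eq:down}, chains that start at time $-1$ and have cost at most one satisfy $\|u(-\tau_{j+1})\|\leq2^{j+1}$. Apply \eqref{eq:split} on $[-\tau_{j+1},0]$, together with $\|S(\tau)\xi\|_{C^{2\kappa}}\leq C\tau^{-\kappa}\|\xi\|$, and let the cost tend to zero. We get
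$$
\sup_{\xi\in\cA}\|\xi\|_{C^{2\kappa}}\leq C2^{j(1+\eta)}.
$$
This proves (iii), since $\kappa$ can be taken arbitrarily close to $1/4$.

It remains to show $K(t)\subset K_{\min}(t)$. The backward boundedness used in \cite{CK} is not available here, and we replace it by recurrence, as in \cite{Cr}. By Poincar\'e's recurrence theorem, for almost every $\omega$ there are a ball $B$ and times $s_n\to-\infty$ with $K(s_n)\subset B$. The set of such $\omega$ is $\theta$-invariant. By (ii), $K(t)\subset U(t,s_n;B)$ for large $n$. As $K_{\min}(t)$ is closed and attracts $B$, it contains $K(t)$.
\end{proof}

\subsection{Invariance}
As in \cite[Proposition 4.3]{CK}, strictness turns negative invariance into invariance.

\begin{theorem}\label{thm:invariance}
For all $\omega$ as in Theorem \ref{thm:attractor},
$$
U_\omega(t,s;\cA(\theta_s\omega))=\cA(\theta_t\omega),\qquad\forall t\geq s.
$$
\end{theorem}

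\begin{proof}
We keep the notation of the previous proof. For every $r<s$, negative invariance and strictness give
$$
U(t,s;K(s))\subset U(t,s;U(s,r;K(r)))=U(t,r;K(r))\subset U(t,r;X).
$$
Intersecting over $r$, we obtain $U(t,s;K(s))\subset K(t)$. The other inclusion is Theorem \ref{thm:attractor}(ii).
\end{proof}

\begin{remark}
The attraction property can be stated without set-valued maps. By Theorem \ref{thm:process}(iii), for any countable $B\subset X$, bounded or not, and any deterministic sequence $s_n\to-\infty$,
$$
\dist\big(\{u^{s_n,\xi}(0):\xi\in B\},\cA^0\big)\to0\qquad\text{almost surely}.
$$
\end{remark}

\begin{remark}
Suppose that, for some $\sigma$, the solutions have a version which is a flow, jointly continuous in $(t,s,\xi)$. Limits of simple chains are then trajectories of that flow, so it coincides almost surely with $U^0$. In this case $U^0$ is strict, and $\cA^0$ is the invariant random attractor of the flow in the sense of \cite{CF}.
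\end{remark}

\section{Examples and small noise}\label{sec:ex}

\noindent We close with two classes of systems covered by our results, and with a comparison between $\cA$ and the deterministic attractor.

\subsection{Examples}
In general, neither of the following systems preserves an order.

\begin{example}
Consider the vector Ginzburg--Landau equation
$$
\partial_tu=\partial_x^2u+Mu-|u|^2u+\sigma(u)\dot W,
$$
where $M$ is any matrix and the norm is Euclidean. If $|w|\leq\eps|v|$ with $\eps\leq1$ and $v\neq0$, then
$$
\partial(v;f(v+w))=\frac{v\cdot f(v+w)}{|v|}\leq-(1-C\eps)|v|^3+C|v|.
$$
Hence \ref{H1}--\ref{H2} hold with $\eta=2$. The results apply to every $\sigma$ whose Lipschitz constant on the ball of radius $R$ is $O(R^\nu)$ for some $\nu<1/2$. For $m=1$ this includes the stochastic Allen--Cahn equation with an arbitrary Lipschitz noise coefficient.
\end{example}

\begin{example}
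Let the $d_k$ be arbitrary, and let $f_k(u)=-a_ku_k^{2n+1}+P_k(u)$, where $n\geq1$, $a_k>0$ and $P_k$ is a polynomial of degree at most $2n$. For the maximum norm and $v\neq0$,
$$
\partial(v;w)=\max\{w_k\,{\rm sign}\,v_k:|v_k|=|v|\}.
$$
Thus \ref{H1}--\ref{H2} hold with $\eta=2n$, and every $\nu<n/2$ is allowed in \ref{H3}.
\end{example}

\subsection{The limit of small noise}
For $0\leq\eps\leq1$, let $\cA_\eps$ be the attractor $\cA$ obtained with $\eps\sigma$ in place of $\sigma$. When $\eps=0$, Gronwall's lemma shows that $U$ is the deterministic semiflow, so $\cA_0$ is its global attractor. The next result is the analogue, in the present setting, of the upper semicontinuity theorem of \cite{CLR}.

\begin{theorem}
Assume \ref{H1}--\ref{H3}. Then, for every $1\leq p<\infty$,
$$
\lim_{\eps\to0}\E\,\dist(\cA_\eps,\cA_0)^p=0.
$$
\end{theorem}

\begin{proof}
The moment bounds of Lemma \ref{lem:shell} and Theorem \ref{thm:attractor} are uniform in $\eps$. It is therefore enough to prove convergence in probability.

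Let $h>0$. Choose an integer $T$ such that every deterministic solution is within $h$ of $\cA_0$ after time $T$. By \eqref{eq:down}, there is $R$, independent of $\eps$, with the following property. On an event $E_\eps$ of probability at least $1-h$, all chains with $s(u)\leq-T-1$ and $J(u)\leq1$ satisfy $\|u\|<R$ on $[-T,0]$.

Restrict these chains to the starting time $-T$. For small $\eps$, apply Proposition \ref{prop:holder} on successive unit intervals, with $g=\eps\sigma_R$, $L=C_R\eps$ and $\delta=C_R$. We obtain a random variable $\zeta_\eps$ with $\E\zeta_\eps\leq C\eps$ such that, on $E_\eps$, all the restricted chains satisfy $\|Z^u\|\leq\zeta_\eps$ on $[-T,0]$.

Let $\bar u$ be the deterministic solution with $\bar u(-T)=u(-T)$. It is bounded in terms of $R$, and Gronwall's lemma gives
$$
\|u(0)-\bar u(0)\|\leq C\big(J(u)+\zeta_\eps\big),
$$
with $C$ independent of $\eps$. Every point of $\cA_\eps$ is a limit of such values $u(0)$ with $J(u)\to0$. Hence $\dist(\cA_\eps,\cA_0)\leq h+C\zeta_\eps$ on $E_\eps$, and
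$$
\limsup_{\eps\to0}\PP\big(\dist(\cA_\eps,\cA_0)>2h\big)\leq h.
$$
Since $h$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
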